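# Ramsey numbers of loose cycles versus cliques

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $R(C_\ell^r,K_t^r)=O(t^{\ell/(\ell-1)})$ for all fixed $r,\ell\ge3$, where $C_\ell^r$ is the $r$-uniform loose cycle of length $\ell$. The case $\ell=5$ proves a 2013 conjecture of Kostochka, Mubayi and Verstraëte and determines $R(C_5^r,K_t^r)$ up to a polylogarithmic factor. The theorem also gives the upper bound in their conjecture for general $\ell$, and proves a conjecture of Nie and Verstraëte on Berge cycles.

## 1. Introduction

A *loose $\ell$-cycle* consists of $\ell$ cyclically ordered edges such that consecutive edges share exactly one vertex, these $\ell$ vertices are distinct, and all other pairs of edges are disjoint. The Ramsey number $R(C_\ell^r,K_t^r)$ is the least $n$ such that every $n$-vertex $r$-graph contains a loose $\ell$-cycle or an independent set of size $t$.

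Kostochka, Mubayi and Verstraëte [6] proved that $R(C_3^r,K_t^r)=t^{3/2+o(1)}$ and $R(C_5^r,K_t^r)=\Omega((t/\log t)^{5/4})$ for all $r\ge3$. They made the following conjectures, restated in [7] and [10] respectively.

**Conjecture A.** For every $r\ge3$, $R(C_5^r,K_t^r)=O(t^{5/4})$.

**Conjecture B.** For all $r,\ell\ge3$, $R(C_\ell^r,K_t^r)=t^{\ell/(\ell-1)+o(1)}$.

To our knowledge, the best previous upper bounds are as follows.

| Range | Upper bound | Source |
|---|---|---|
| $\ell=3$ | $O(t^{3/2}/\sqrt{\log\log t})$ | Basu, Dhawan, Methuku [2] |
| $r=3$, $\ell=4$ | $t^{4/3+o(1)}$ | reported by Nie, Verstraëte [10] |
| $r=3$, $\ell\ge5$ | $O(t^{1+1/\lfloor(\ell+1)/2\rfloor})$ | Méroueh [7] |
| $r\ge4$, odd $\ell\ge5$ | $O(t^{1+1/\lfloor \ell/2\rfloor})$ | Méroueh [7] |
| $r\ge4$, even $\ell$ | $O(t^{1+1/(\ell/2-1)})$, with a polylogarithmic saving | Collier-Cartaino, Graber, Jiang [3] |

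For $\ell=5$ these give $O(t^{4/3})$ when $r=3$ and $O(t^{3/2})$ when $r\ge4$.

Nie and Verstraëte [10] studied the relaxation in which all non-trivial Berge $\ell$-cycles are forbidden. This family includes the loose cycle. They conjectured the upper bound $t^{\ell/(\ell-1)+o(1)}$ for all $r,\ell\ge3$ and proved it for $r=3$ and even $\ell$.

**Theorem 1.** For all $r,\ell\ge3$ there is $\gamma>0$ such that every $n$-vertex $r$-graph $H$ with no loose $\ell$-cycle satisfies $\alpha(H)\ge\gamma n^{1-1/\ell}$. Consequently,
$$R(C_\ell^r,K_t^r)=O\big(t^{\ell/(\ell-1)}\big).$$

This improves the exponent for all $r\ge3$ and $\ell\ge4$, except for $(r,\ell)=(3,4)$, where it removes the factor $t^{o(1)}$. It has three consequences.

1. Conjecture A holds, and $R(C_5^r,K_t^r)=t^{5/4+o(1)}$ for every $r\ge3$.
2. The Nie–Verstraëte conjecture holds for all $r,\ell\ge3$.
3. The upper bound in Conjecture B holds for all $r,\ell\ge3$.

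We do not prove the lower bound in Conjecture B. By [10, Theorem 2], the lower bound $\Omega((t/\log t)^{\ell/(\ell-1)})$ holds if, for all large $n$, there are $n$-vertex graphs of girth greater than $2\ell$ with $\Omega(n^{1+1/\ell})$ edges. Thus Conjecture B now follows from the Erdős–Simonovits girth conjecture.

**Method.** Our starting point is the codegree dichotomy that Nie [9] used for random Turán problems, combining ideas from [1] and [8]. One repeatedly deletes the edges through a set of small codegree. Either many edges survive, and configurations can be built in them by greedy expansion, or many edges are controlled by a smaller shadow. We iterate this dichotomy on edges that carry extra coordinates. The outcome, Lemma 2, is a weighted form of Füredi's delta-system lemma [5].

The extra coordinates describe *tiles*, which replace the levels of a breadth-first search. A tile of rank $c$ has at least $n^{c/\ell}$ vertices. We cover a constant fraction of the vertices by tiles of the largest possible rank and sample whole tiles at random. If this gives no large independent set, the obstructing edges yield a tile of larger rank.

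## 2. Conventions and the dichotomy

Fix $r$, $\ell$ and $H$ as in Theorem 1, with vertex set $V=[n]$. Implicit constants depend only on $r$ and $\ell$. Put
$$q=2n^{1/\ell}.$$

Let $G\supseteq H$ be a maximal hypergraph on $V$ that has edge sizes in $\{2,\dots,r\}$ and no loose $\ell$-cycle. This is a version of the sunflower reduction in [6]. All paths below lie in $G$.

A *path* of length $j\ge1$ from $v_0$ to $v_j$ consists of edges $e_1,\dots,e_j$ and distinct *joints* $v_0,\dots,v_j$ such that $v_0\in e_1$, $v_j\in e_j$, $e_i\cap e_{i+1}=\{v_i\}$, and nonconsecutive edges are disjoint. A path of length $0$ is a single vertex. A path *avoids* a set if none of its vertices lies in that set. Since $G$ has no loose $\ell$-cycle:

> **(C)** There are no two paths of total length $\ell$ that have the same two distinct ends and no other common vertex.

By *thinning* we mean using the standard fact that a loopless digraph with out-degrees at most $d$ has an independent set containing at least a $1/(2d+1)$ fraction of its vertices.

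Let $\mathcal F$ be a family of $N$-tuples. For $I\subseteq[N]$, let $\operatorname{cl}(I)$ be the set of coordinates $j$ such that any two tuples of $\mathcal F$ agreeing on $I$ also agree at $j$. This is a closure operator. The set of coordinates on which two given tuples agree is closed.

**Lemma 2.** For all $N,s\ge1$ there is $\delta>0$ such that every finite nonempty family of $N$-tuples with positive weights has a subfamily $\mathcal F$, carrying at least a $\delta$ fraction of the weight, with the following property. For every $\tau\in\mathcal F$, every set $Z$ closed with respect to $\mathcal F$, and every set $W$ of at most $s$ values, some $\tau'\in\mathcal F$ agrees with $\tau$ on $Z$ and has $\tau'_j\notin W$ for all $j\notin Z$.

*Proof.* We proceed in rounds. Let $\operatorname{cl}_0$ be the closure operator of the family at the start of a round. An *$I$-fibre* is a nonempty set consisting of all remaining tuples with prescribed values on $I$. Call it *thin* if there is a set $W$ of at most $s$ values such that each of its tuples has an entry in $W$ at some coordinate outside $\operatorname{cl}_0(I)$. Delete thin fibres one at a time until none remains.

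If at least half of the weight survives, the survivors have the required property. Indeed, a set closed for the survivors is also closed for $\operatorname{cl}_0$, and no surviving fibre is thin.

Otherwise, in each deleted $I$-fibre keep a part carrying at least $1/(Ns)$ of its weight on which some coordinate $j\notin\operatorname{cl}_0(I)$ is constant. Then keep only the parts belonging to the pair $(I,j)$ of greatest total weight. Different deleted $I$-fibres have different values on $I$, so $j\in\operatorname{cl}(I)$ in the resulting family. This family carries at least $1/(2^{N+1}N^2s)$ of the weight at the start of the round. Use it for the next round.

Closures only grow on passing to subfamilies, so the second alternative occurs at most $N2^N$ times. ∎

## 3. Tiles

**Definition.** Let $0\le c\le\ell$. A *tile of rank $c$*, or *$c$-tile*, is a set $A\subseteq V$ with $|A|\ge q^c$, equipped with:

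- a set $B\subseteq V\setminus A$ with $|B|\le3r\ell|A|$;
- sets $X_i\subseteq V$ with $|X_i|\le\frac12q^{i-1}|A|$, for $1\le i\le\ell-c$;
- *labels* $f_1,\dots,f_h:A\to\mathbb Z$, where $0\le h\le rc$;
- a function $\theta:2^{[h]}\to\{2,\dots,c\}\cup\{*\}$.

The *pattern* of distinct $v,v'\in A$ is $\{k:f_k(v)=f_k(v')\}$. Call $J\subseteq[h]$ *odd* if $\theta(J)\ne*$ and $\ell-\theta(J)$ is odd. We require:

- **(T1)** If $v,v'$ have pattern $J$ and $\theta(J)\ne*$, they are joined by a path of length $\theta(J)$ whose other vertices all lie in $B$.
- **(T2)** If $v,v'$ have pattern $J$ and $\theta(J)=*$, then every path between them that has length $i\le\ell-c$ and avoids $B$ has all its joints in $X_i$.
- **(T3)** The intersection of two odd sets is odd.

A set $U$ *contains* the tile if $A\subseteq U$. The sets $B$ and $X_i$ may lie anywhere in $V$. Every singleton is a $0$-tile. There is no $\ell$-tile, since $q^\ell>n$.

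The next lemma develops the monotone path argument of Erdős, Faudree, Rousseau and Schelp [4], using sign vectors as in Méroueh [7].

**Lemma 3.** Let $A$ be a $c$-tile with $c\le\ell-1$. There are disjoint sets $A^\circ\subseteq A$ and $B^\circ\supseteq B$, with $|A^\circ|=\Omega(|A|)$ and $|B^\circ|=O(|A|)$, such that every edge of $G$ containing two vertices of $A^\circ$ meets $B^\circ$. In particular, $A^\circ$ is independent.

*Proof.* Put $A_1=A\setminus X_1$, so $|A_1|\ge|A|/2$. For $v,v'\in A_1$, define
$$\sigma(v,v')=\big(\operatorname{sign}(f_k(v')-f_k(v))\big)_{k\le h}.$$
For $\sigma\in\{-1,0,1\}^h$, a *$\sigma$-path* is a path avoiding $B$ whose joints $v_0,\dots,v_j$ lie in $A_1$ and satisfy $\sigma(v_{i-1},v_i)=\sigma$ for all $i$. By monotonicity, any two of its joints have pattern $J=\{k:\sigma_k=0\}$.

There is no $\sigma$-path of length $\ell$. If $\theta(J)=*$, its first edge would contradict (T2). Otherwise its first $\ell-\theta(J)$ edges and the path from (T1) would contradict (C).

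For $v\in A_1$, let $j_\sigma(v)$ be the largest $j\in\{0,\dots,\ell\}$ with this property: for every $W\subseteq V\setminus\{v\}$ of size at most $r(\ell-j)$, some $\sigma$-path of length $j$ ends at $v$ and avoids $W$. The property holds for $j=0$ and fails for $j=\ell$. Let $W_\sigma(v)$ witness its failure for $j_\sigma(v)+1$, and put $W(v)=\bigcup_\sigma W_\sigma(v)$. Then $v\notin W(v)$ and $|W(v)|=O(1)$.

By pigeonholing and thinning, there is $A^\circ\subseteq A_1$ of size $\Omega(|A|)$ on which every $j_\sigma$ is constant and which is disjoint from
$$B^\circ=B\cup\bigcup_{v\in A^\circ}W(v).$$

Suppose an edge $e$ contains distinct $v,v'\in A^\circ$ and avoids $B^\circ$. Put $\sigma=\sigma(v,v')$ and $j=j_\sigma(v)=j_\sigma(v')$. The set $W_\sigma(v')\cup(e\setminus\{v\})$ omits $v$ and has size at most $r(\ell-j)$. Hence some $\sigma$-path of length $j$ ends at $v$ and avoids this set. Appending $e$ gives a $\sigma$-path of length $j+1$ that ends at $v'$ and avoids $W_\sigma(v')$, a contradiction. ∎

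We also need to control cycles in which two consecutive edges share two vertices. For $3\le i\le\ell$ and $v\in V$, let $Y_i(v)$ be the set of vertices $z$ for which there exist:

- an edge $\{v,v^*\}\in G$ with $z\notin\{v,v^*\}$, and
- two paths from $v$ to $z$, of total length $i$, whose vertex sets meet exactly in $\{v,v^*,z\}$.

**Lemma 4.** If $U\subseteq V$ contains no $i$-tile, then $\sum_{v\in U}|Y_i(v)|=O(nq^i)$.

*Proof.* Fix $z$ and let $L=\{v\in U:z\in Y_i(v)\}$. It suffices to show $|L|=O(q^i)$. For each $v\in L$, fix a witnessing vertex $v^*$ and paths $P_v,Q_v$.

Colour $V$ uniformly at random with four colours. Keep $v\in L$ if $v$ has colour 1, $v^*$ has colour 2, and the vertices of $P_v$ and of $Q_v$ outside $\{v,v^*,z\}$ have colours 3 and 4 respectively. For some colouring, the set $A$ of kept vertices has size $\Omega(|L|)$. Let
$$B=\bigcup_{v\in A}\big((V(P_v)\cup V(Q_v))\setminus\{v\}\big).$$
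Then $B\cap A=\emptyset$ and $|B|\le r\ell|A|$.

Take distinct $u,v\in A$. If $u^*=v^*$, the edges $\{u,u^*\}$ and $\{v^*,v\}$ form a path of length 2. Otherwise $P_u$ and $Q_v$ meet only in $z$, so they form a path of length $i$ from $u$ to $v$.

Thus (T1)–(T3) hold with the single label $f_1(v)=v^*$, with $\theta(\{1\})=2$ and $\theta(\emptyset)=i$, and with all $X_j$ empty. Since $U$ contains no $i$-tile, $|A|<q^i$. ∎

## 4. Sampling tiles

We now begin the proof of Theorem 1. For $c=\ell,\ell-1,\dots,0$ in turn, choose a maximal family of disjoint $c$-tiles among the vertices not yet covered. These families partition $V$. So for some $c$, the union $U$ of the chosen $c$-tiles satisfies
$$|U|\ge n/(\ell+1),\qquad U\text{ contains no tile of rank greater than }c.\tag{1}$$

We know that $c\neq\ell$. If $c=\ell-1$, Lemma 3 gives $\alpha(H)=\Omega(q^{\ell-1})$, as required. Assume from now on that $c\le\ell-2$.

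Let $\mathcal A$ be the chosen family of $c$-tiles. Apply Lemma 3 to each of them and put $U^\circ=\bigcup_{A\in\mathcal A}A^\circ$, so $|U^\circ|=\Omega(n)$. Whenever a tile $A\in\mathcal A$ is under discussion, $B,B^\circ,X_i,f_k,h,\theta$ denote its data.

Let $\lambda$ be sufficiently large in terms of $r$ and $\ell$. **No implicit constant below depends on $\lambda$.** Set
$$p=\frac1{\lambda q}.$$
It suffices to prove $\alpha(H)\ge p|U^\circ|/2$. Suppose otherwise. We will construct a tile that contradicts (1).

### Weights

Call an edge of $G$ *basic* if it is inclusion-minimal among the edges of size at least 3. Every edge of $H$ contains a basic edge.

Select each $A\in\mathcal A$ independently with probability $p$. Inside the union of the corresponding sets $A^\circ$, choose a maximal matching $M$ of basic edges. The uncovered vertices of this union are independent in $H$. Hence the weights $w(e)=\Pr(e\in M)$ satisfy
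$$\sum_e w(e)\ge\frac{p|U^\circ|-\alpha(H)}r=\Omega(pn).$$
We consider only edges of positive weight. They all lie in $U^\circ$.

At most one edge of $M$ contains a given vertex, and $M$ meets only selected tiles. Therefore:

> **(W)** The edges that contain a given vertex and meet each of $j$ given distinct tiles of $\mathcal A$ have total weight at most $p^j$.

Discard every edge that, for some $A\in\mathcal A$, meets both $A$ and $(B^\circ\cup X_2)\setminus A$. By (W), this loses weight at most $\sum_A O(q|A|)p^2=O(pn/\lambda)$.

Also discard every edge containing a vertex $v$ such that $|Y_i(v)|>\lambda q^i$ for some $i$ with $\max(3,c+1)\le i\le\ell$. By (1) and Lemma 4, $U$ has $O(n/\lambda)$ such vertices. So this too loses weight $O(pn/\lambda)$.

The remaining edges have total weight $\Omega(pn)$, and each such edge $e$ satisfies:

- **(E1)** If $e$ meets $A\in\mathcal A$, then $e$ avoids $B$, $|e\cap A|=1$, and $e\setminus A$ avoids $X_2$.
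- **(E2)** If $v\in e$ and $\max(3,c+1)\le i\le\ell$, then $|Y_i(v)|\le\lambda q^i$.

For (E1), note that $e\cap A\subseteq A^\circ$. Thus $e$ avoids all of $B^\circ$, and Lemma 3 gives $|e\cap A|=1$.

### Applying the dichotomy

By pigeonholing and a random colouring, we may keep weight $\Omega(pn)$ and assume that all edges have the same size $m\ge3$ and are rainbow in a fixed colouring $V\to[m]$. Call the elements of $[m]$ *positions*. Write $e(a)$ for the vertex of $e$ with colour $a$, and $e(S)=\{e(a):a\in S\}$.

Encode $e$ as a tuple with the following coordinates for each position $a$:

- coordinate $a$ holds $e(a)$;
- coordinate $T_a$ holds the tile of $\mathcal A$ containing $e(a)$;
- coordinate $(a,k)$, for $1\le k\le r\ell$, holds the label $f_k(e(a))$ in that tile, or $0$ if $k>h$.

Apply Lemma 2 with $N=m(2+r\ell)$ and $s=\ell N$. We obtain a family $\mathcal F$ of edges with weight $\Omega(pn)$. All closures now refer to $\mathcal F$. Write $\langle I\rangle=\operatorname{cl}(I)\cap[m]$, omitting set braces where convenient. Note that $\operatorname{cl}(a)$ contains $T_a$ and every $(a,k)$.

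Given $e_1,\dots,e_j\in\mathcal F$ with $j<\ell$ and a closed set $Z$, Lemma 2 provides $e_{j+1}\in\mathcal F$ that agrees with $e_j$ on $Z$ and whose other entries occur in none of the earlier tuples. We call this *extending over $Z$*.

## 5. The structure of $\mathcal F$

**(P1)** *For every position $a$, $\langle a\rangle=\{a\}$.*

Otherwise $e(a)$ determines a second vertex of $e$, which lies in a different tile. Then (W) gives $w(\mathcal F)\le p^2n\le pn/\lambda$, a contradiction.

**(P2)** *If $Z$ is closed and $S=Z\cap[m]$ has $2\le|S|<m$, then $|S|=2$ and $e(S)\in G$ for every $e\in\mathcal F$.*

If $e(S)\notin G$, then adding it to $G$ creates a loose $\ell$-cycle, by maximality. By Lemma 2, some edge of $\mathcal F$ contains $e(S)$ and has all its other vertices outside that cycle. Substituting this edge gives a loose $\ell$-cycle in $G$. So $e(S)\in G$, and $|S|=2$ because $e$ is basic.

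Call a pair of positions $\{a,b\}$ *heavy* if $\langle a,b\rangle=\{a,b\}$. Let $\Gamma$ be the graph of heavy pairs on $[m]$. By (P2), heavy pairs give edges of $G$, and every other pair satisfies $\langle a,b\rangle=[m]$. Moreover, the set of positions in which two distinct edges of $\mathcal F$ agree is empty, a singleton, or a heavy pair.

**(P3)** *The graph $\Gamma$ is triangle-free.*

Suppose $\{a,b,x\}$ spans a triangle. Any $e\in\mathcal F$ then gives a triangle of 2-edges in $G$, which we expand greedily. Consider a cycle of length less than $\ell$ whose edges all have the form $e(S)$, with $e\in\mathcal F$ and $S$ a pair in $\{a,b,x\}$. Choose one such edge. By Lemma 2, some edge of $\mathcal F$ contains it and has its vertex in the third of these positions outside the cycle. Replacing the chosen edge by the two pairs through this vertex lengthens the cycle by one. We eventually reach length $\ell$, a contradiction.

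For distinct positions $a,x$, call $x$

- *$a$-free* if $\langle T_a,x\rangle=\{x\}$;
- *$a$-expanding* if $\langle T_a,x\rangle\not\subseteq\{a,x\}$.

Since $\langle T_a,x\rangle\subseteq\langle a,x\rangle$, every $a$-expanding $x$ satisfies $\langle a,x\rangle=[m]$. If $x$ is neither $a$-free nor $a$-expanding, then $\langle T_a,x\rangle=\{a,x\}$, so $\{a,x\}$ is heavy.

**Lemma 5.** Fix a position $a$.

1. Let $e\in\mathcal F$ and let $A\in\mathcal A$ contain $e(a)$. Suppose $Z$ is closed, $T_a\in Z$, and $Z\cap[m]=\{u\}$ with $u\ne a$. Then $J(Z)=\{k\le h:(a,k)\in Z\}$ is odd for $A$.
2. At most one position is $a$-free.
3. If $\{a,x\}$ and $\{x,y\}$ are heavy and $y\ne a$, then $y$ is $a$-expanding.

*Proof.* (1) Put $J=J(Z)$. Starting from $e_1=e$, extend alternately over $Z$ and $\operatorname{cl}(a)$. By (P1), for $2\le2j\le\ell$ the edges $e_1,\dots,e_{2j}$ form a path from $e_1(a)$ to $e_{2j}(a)$, with joints alternating between positions $a$ and $u$. Both closed sets contain $T_a$. So every $e_i(a)$ lies in $A$, and the path avoids $B$ by (E1).

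The ends have pattern $J$. Indeed, the coordinates $(a,k)$ with $k\in J$ never change. The others change at the first extension and never return to their initial values.

If $\theta(J)=*$, then (T2) applied to $e_1,e_2$ gives $e(u)\in X_2$, contrary to (E1). If $\ell-\theta(J)$ is even, the path with $2j=\ell-\theta(J)$ and the path from (T1) contradict (C). Hence $J$ is odd.

(2) Fix any $e\in\mathcal F$, and let $A\in\mathcal A$ contain $e(a)$. Suppose $u\ne u'$ are $a$-free. Put $Z=\operatorname{cl}(T_a,u)$ and $Z'=\operatorname{cl}(T_a,u')$. By part 1 and (T3), $J=J(Z)\cap J(Z')$ is odd. Since $\theta(J)\le c\le\ell-2$, the odd number $j=\ell-\theta(J)$ is at least 3.

Starting from $e_1=e$, extend alternately over $Z$ and $Z'$ to obtain $e_1,\dots,e_j$. These edges form a path that avoids $B$ and joins the distinct vertices $e_1(a),e_j(a)\in A$. Both closed sets have been used, so the ends have pattern $J$. Together with (T1), this contradicts (C).

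(3) By (P3), $\{a,y\}$ is not heavy. So if $y$ is not $a$-expanding, it is $a$-free. Fix $e$ and $A$ as before, and put $Z=\operatorname{cl}(T_a,y)$ and $J=J(Z)$. By part 1, $\ell-\theta(J)-1$ is even and at least 2. Take the path of this length constructed in part 1, and replace $e_1$ by the two edges $e_1(\{a,x\})$ and $e_1(\{x,y\})$. The resulting path and (T1) contradict (C). ∎

**Lemma 6.** Let $\mathcal F'\subseteq\mathcal F$ have weight $\Omega(pn)$, and suppose that some position is $a$-expanding. There are $A\in\mathcal A$ and $E\subseteq\mathcal F'$ such that $R=\{e(a):e\in E\}\subseteq A$, no two edges of $E$ agree in an $a$-expanding position, and
$$|E|=\Omega(p^{-2}|A|),\qquad |E|=\Omega(p^{1-m}|R|).\tag{2}$$

*Proof.* By averaging, there are $A\in\mathcal A$ and $\eta=\Omega(1)$ such that $\mathcal F_A=\{e\in\mathcal F':e(a)\in A\}$ has weight at least $\eta p|A|$.

Say that $e\in\mathcal F_A$ *blocks* every edge of $\mathcal F_A$ that agrees with it in some $a$-expanding position, including $e$ itself. For a fixed such position $x$, all these edges agree with $e$ in a further position outside $\{a,x\}$. They therefore contain $e(x)$ and meet the same three distinct tiles. By (W), $e$ blocks weight at most $rp^3$.

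Start with $E=\emptyset$. While $|E|<\eta|A|/(2rp^2)$, the edges not blocked by $E$ have weight at least $\eta p|A|/2$. So for some $v\in A$, the unblocked edges with $e(a)=v$ have weight at least $\eta p/2$. Each edge has weight at most $p^m$ by (W), so there are at least $\eta p^{1-m}/2$ of them. No two agree in an $a$-expanding position $x$, since $\langle a,x\rangle=[m]$. Add them all to $E$.

Each step adds at most one vertex to $R$, so (2) holds when the process stops. ∎

## 6. A tile of larger rank

Put $c'=c+2$, except that $c'=3$ if $c=0$ and $m\ge4$. In all cases $c+2\le c'\le\ell$.

We will choose a position $a$, an $a$-expanding position $y$, and $A,E,R$ as in Lemma 6. The new tile will be
$$A'=\{e(y):e\in E\}\subseteq U,\qquad |A'|=|E|.$$

### 6.1 Edges that agree in position $a$

Let $\mathcal S$ consist of $\{a\}$ and the heavy pairs containing $a$. Along with $a,y,A,E$, we choose a set $D\subseteq V\setminus A'$ with $|D|\le r\ell|E|$ and a function $\kappa:\mathcal S\to\{2,\dots,c'\}\cup\{*\}$. They will satisfy the following conditions. In the first two, $e,e'$ are any edges of $E$ that agree in exactly the positions $S\in\mathcal S$.

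- **(K1)** If $\kappa(S)\ne*$, some path of length $\kappa(S)$ from $e(y)$ to $e'(y)$ has all its vertices in $e\cup e'\cup D$.
- **(K2)** If $\kappa(S)=*$, then $m\ge4$. Moreover, if a path of length $i\le\ell-c'$ joins $e(y)$ to $e'(y)$ and has no other vertex in $e\cup e'$, then $i+2>c$ and all its joints lie in $Y_{i+2}(e(a))$.
- **(K3)** If $\ell-\kappa(S)$ is an odd number for two different heavy pairs $S\in\mathcal S$, then so is $\ell-\kappa(\{a\})$.

The value $\kappa(\{a\})=2$ always satisfies (K1), using the path $e,e'$. Unless stated otherwise, we use this value, take $D=\emptyset$, and apply Lemma 6 with $\mathcal F'=\mathcal F$. Condition (K3) will be vacuous except in Case 2.

**Case 1: $\Gamma$ has an isolated vertex $a$.** Every other position is $a$-free or $a$-expanding. Since $m\ge3$, Lemma 5(2) provides an $a$-expanding position $y$. Here $\mathcal S=\{\{a\}\}$, so nothing more is needed.

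**Case 2: $\Gamma$ contains a path $a,x,y$.** By Lemma 5(3), $y$ is $a$-expanding. Put $\kappa(\{a,x\})=2$, using the path $e(\{y,x\}),\,e'(\{x,y\})$. If $m=3$, then by (P3) the only other member of $\mathcal S$ is $\{a\}$, and we are done.

If $m\ge4$, put $\kappa(S)=3$ for every $S\in\mathcal S$ other than $\{a,x\}$, including $S=\{a\}$. For such $S$ we have $x,y\notin S$, so
$$e,\quad e'(\{a,x\}),\quad e'(\{x,y\})$$
is a path as required in (K1). Among any two heavy pairs in $\mathcal S$, one has the value $3=\kappa(\{a\})$. This gives (K3).

**Case 3: neither case applies.** Then $\Gamma$ is a perfect matching, so $m\ge4$. Take two of its edges, $\{b,b^*\}$ and $\{d,d^*\}$. By Lemma 5(2), we may assume that $d$ is $b$-expanding.

Call $e\in\mathcal F$ *returning* if there is a path $P_e$ of length at most $c$ from $e(d)$ to $e(b)$ such that
$$V(P_e)\cap e=e(\{d,b,b^*\})$$
and $e(b^*)$ lies only in its last edge. Such a path is also a path from $e(d)$ to $e(b^*)$.

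*Case 3a: the non-returning edges carry at least half the weight of $\mathcal F$.* Let $\mathcal F'$ consist of these edges. Take $(a,y)=(b,d)$ and $\kappa(\{b,b^*\})=*$.

To check (K2), let $e,e'$ and a path $P$ of length $i$ be as stated there. Appending $e'$ to $P$ gives a path of length $i+1$ that meets every requirement on $P_e$ except possibly the length bound. Since $e$ is not returning, $i+1>c$.

Now let $z$ be a joint of $P$. Follow $e$ from $e(b)$ to $e(d)$, and then follow $P$ to $z$. Separately, follow $e'$ from $e(b)$ to $e'(d)$, and then follow $P$ backwards to $z$. These two paths have total length $i+2$ and meet exactly in $\{e(b),e(b^*),z\}$. Since $e(\{b,b^*\})\in G$, we get $z\in Y_{i+2}(e(b))$.

*Case 3b: the returning edges carry more than half the weight.* Fix $P_e$ for each returning edge. For some $1\le j\le c$, the edges for which $P_e$ has length $j$ form a family $\mathcal F'$ of weight $\Omega(pn)$. Take $a=d$. By Lemma 5(2), we can choose a $d$-expanding $y\in\{b,b^*\}$. Apply Lemma 6.

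For distinct $e,e'\in E$, draw an arc $e'\to e$ if either

- $P_{e'}$ contains $e(y)$, or
- $e$ and $e'$ agree on $\{d,d^*\}$ and $P_{e'}$ meets $e\setminus e'$.

The vertices $e(y)$ are distinct. For fixed $e'$, the sets $e\setminus e'$ in the second condition are pairwise disjoint, because distinct edges of $\mathcal F$ share at most two vertices. So all out-degrees are at most $2r\ell$. Thin $E$ so that no arcs remain, and update $A'$ and $R$. The conclusions of Lemma 6 still hold.

Put $D=\bigcup_{e\in E}(V(P_e)\setminus\{e(y)\})$. Then $D\cap A'=\emptyset$ and $|D|\le r\ell|E|$. If distinct $e,e'\in E$ agree on $\{d,d^*\}$, then $P_{e'}$ meets $e$ only in $e(d)$. Hence $e$ followed by $P_{e'}$ is a path of length $j+1$ from $e(y)$ to $e'(y)$. Put $\kappa(\{d,d^*\})=j+1$.

This establishes (K1)–(K3) in every case.

### 6.2 The set $A'$ is a $c'$-tile

**Size.** By (2), $|A'|=\Omega(\lambda^2q^2|A|)$, so $|A'|\ge q^{c+2}$ for large $\lambda$. If $m\ge4$, then (2) also gives $|A'|=\Omega(\lambda^3q^3|R|)$, so $|A'|\ge q^3$. Thus $|A'|\ge q^{c'}$.

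**The sets $B'$ and $X_i'$.** Put
$$B'=B\cup D\cup\bigcup_{e\in E}(e\setminus\{e(y)\}).$$
This set is disjoint from $A'$ by (E1), the choice of $D$, and the colouring. For large $\lambda$,
$$|B'|\le3r\ell|A|+(r\ell+r)|A'|\le3r\ell|A'|.$$

For $1\le i\le\ell-c'$, put
$$X_i'=\begin{cases}X_{i+2}\cup\bigcup_{v\in R}Y_{i+2}(v)&\text{if }m\ge4\text{ and }i+2>c,\\ X_{i+2}&\text{otherwise.}\end{cases}$$
By (2),
$$|X_{i+2}|\le q^{i+1}|A|=O(\lambda^{-2})\,q^{i-1}|A'|.$$
When the additional union is present, (E2) and (2) bound its size by
$$\lambda q^{i+2}|R|=O(\lambda^{-2})\,q^{i-1}|A'|.$$
Hence $|X_i'|\le\frac12q^{i-1}|A'|$ for large $\lambda$.

**Labels.** Give $e(y)\in A'$ the labels
$$f_1(e(a)),\dots,f_h(e(a)),\quad e(1),\dots,e(m).$$
There are $h+m\le rc'$ of them. Write a set of label indices as $(J,S)$, with $J\subseteq[h]$ and $S\subseteq[m]$. With the convention $*+2=*$, define
$$\theta'(J,S)=\begin{cases}
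\theta(J)+2&\text{if }S=\emptyset,\\
2&\text{if }S=\{u\},\ u\text{ is }a\text{-free, and }J\text{ is odd for }A,\\
\kappa(S)&\text{if }S\in\mathcal S\text{ and }J=[h],\\
*&\text{otherwise.}
\end{cases}$$

**Conditions (T1) and (T2).** Take distinct $e,e'\in E$, and let $(J,S)$ be the pattern of $e(y),e'(y)$. The set $Z$ of coordinates on which the two tuples agree is closed and contains $T_a$. We have $S=Z\cap[m]$ and $J=J(Z)$, and $S$ contains no $a$-expanding position. There are three possibilities.

*Suppose $a\in S$.* Then $S\in\mathcal S$ and $J=[h]$. Condition (T1) follows from (K1). A path from $e(y)$ to $e'(y)$ that avoids $B'$ has no other vertex in $e\cup e'$, so (T2) follows from (K2).

*Suppose $a\notin S$ and $S\ne\emptyset$.* For each $u\in S$ we have $\langle T_a,u\rangle\subseteq S\cap\{a,u\}=\{u\}$, so $u$ is $a$-free. By Lemma 5, $S$ is a singleton and $J$ is odd. Thus $\theta'(J,S)=2$, and $e,e'$ is the path required by (T1).

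*Suppose $S=\emptyset$.* Then $e$ and $e'$ are disjoint and avoid $B$, and $e(a),e'(a)$ have pattern $J$ in $A$. If $\theta(J)\ne*$, add $e$ and $e'$ to the two ends of the path given by (T1) for $A$. This gives (T1) for $A'$.

If $\theta(J)=*$, take any path of length $i\le\ell-c'$ from $e(y)$ to $e'(y)$ that avoids $B'$. Adding $e$ and $e'$ gives a path from $e(a)$ to $e'(a)$ that avoids $B$ and has length $i+2\le\ell-c$. By (T2) for $A$, its joints lie in $X_{i+2}\subseteq X_i'$. This gives (T2) for $A'$.

**Condition (T3).** Let $(J_1,S_1)$ and $(J_2,S_2)$ be distinct odd sets for $\theta'$.

Suppose first that one of $S_1,S_2$ omits $a$, say $S_1$. Then $J_1$ is odd for $A$, and $J_2$ is either odd for $A$ or equal to $[h]$. So $J=J_1\cap J_2$ is odd for $A$. If $S_1\cap S_2=\emptyset$, the intersection has value $\theta(J)+2$ and is therefore odd. Otherwise $S_1\cap S_2=S_1=\{u\}$ with $u$ being $a$-free. The intersection then has value $2=\theta'(J_1,S_1)$, and again it is odd.

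Suppose instead that $a\in S_1\cap S_2$. Then $J_1=J_2=[h]$, and the intersection is $([h],\{a\})$. Either this is one of the two given sets, or it is odd by (K3).

We have shown that $A'\subseteq U$ is a tile of rank $c'>c$, contradicting (1). Therefore
$$\alpha(H)\ge\frac{p|U^\circ|}{2}=\Omega\!\left(\frac{n^{1-1/\ell}}{\lambda}\right).$$
Since $\lambda$ depends only on $r$ and $\ell$, Theorem 1 follows. ∎
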